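\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bS}{\mathbf{S}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\dv}{div}
\renewcommand{\phi}{\varphi}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
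\newtheorem{corollary}[theorem]{Corollary}

\begin{document}
\title{Covering collections that satisfy Chabauty's condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the rational points on any curve of genus at least $2$ over $\QQ$
lift to finitely many unramified covers whose Jacobians have Mordell--Weil rank
smaller than their genus. Over a number field of degree $d$ we obtain rank
smaller than $d$ times the genus. First we show that in a tower of
$p^n$-coverings the ratio of rank to genus is asymptotically at most $d$. We
then prove that, over a $p$-adic field with enough roots of unity, norms of
divisor classes in the tower become divisible by $p$ after four steps. After one
preliminary cover, this forces the ratio strictly below $d$. In particular, the
curves that parametrise the primitive solutions to a generalised Fermat equation
of hyperbolic signature can always be chosen so that Chabauty's method applies.
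\end{abstract}
\maketitle

\section{Introduction}

Darmon and Granville (\cite{DG}) showed that the primitive solutions to
$Ax^r+By^s=Cz^t$, with $1/r+1/s+1/t<1$, come from rational points on finitely
many curves of genus at least $2$. The main tool for finding such points is the
method of Chabauty (\cite{chab}). It applies to a curve $X$ over $\QQ$ of genus
$g$ when $\rk\Jac(X)(\QQ)<g$. Over a number field $K$ of degree $d$ one works in
a Weil restriction, and the corresponding numerical condition is
$\rk\Jac(X)(K)\le d(g-1)$ (see \cite{siksek}).

If the rank is too large, one replaces $X$ by a \emph{covering collection}: a
finite set of unramified covers $\phi_i:D_i\to X$ over $K$ such that
$X(K)=\bigcup_i\phi_i(D_i(K))$. This technique was developed by Wetherell
(\cite{weth}) and Bruin (\cite{bruin:thesis}), among others. Its success depends
on a rank that has to be computed in each case. For instance, Bruin's solution
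of $x^3+y^9=z^2$ (\cite{bruin:239}) needs six elliptic curves over a quartic
field to have rank less than $4$. The rank may grow together with the genus,
and the bounds from descent involve class groups of larger and larger fields.
It is therefore a basic question whether some covering collection always
satisfies the rank condition. Stoll proposed a statement of this kind, under
the name ``eventually small rank'', in a preliminary version of \cite{stoll}.

For Fermat curves of prime degree, McCallum (\cite{mccallum}) obtained
Chabauty's inequality under a hypothesis on class groups. The general results
known to us concern Kim's non-abelian method instead. Coates and Kim (\cite{CK})
used Iwasawa theory to show that it applies to curves with a CM Jacobian,
Ellenberg and Hast (\cite{EH}) treated solvable covers of $\PP^1$, and recently
Zehavi (\cite{zehavi}) established Kim's dimension inequality for projective
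curves over $\QQ$ without such restrictions. An effective height bound for
rational points has also been announced (see \cite[\S2.1]{asiryan} for the
statement). Neither of these lines of work gives Chabauty's inequality for a
cover.

We answer the question over $\QQ$, and its analogue for Weil restrictions over
every number field. By a \emph{curve} we mean a smooth, projective,
geometrically connected curve. An \emph{$N$-covering} of $X$ is a cover over $K$
that becomes the maximal unramified abelian cover of exponent $N$ over $\bar K$.

\begin{theorem}\label{thrm:main}
Let $X$ be a curve of genus at least $2$ over a number field $K$ of degree $d$
and let $c\ge0$. Then $X$ has a covering collection $\{D_i\}$ with
$$\rk\Jac(D_i)(K)\le d\,g(D_i)-c\quad\mbox{for all }i.$$
In particular, every curve of genus at least $2$ over $\QQ$ has a covering
collection in which each curve satisfies Chabauty's condition. The $D_i$ can be
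taken to be $p^{n_i}$-coverings of $3$-coverings of $X$, for any sufficiently
large prime $p$.
\end{theorem}

\begin{corollary}\label{cor:fermat}
Let $A,B,C$ be nonzero integers and let $1/r+1/s+1/t<1$. There are finitely many
curves $D_i$ over $\QQ$ with $\rk\Jac(D_i)(\QQ)<g(D_i)$, and nonconstant
functions $\phi_i\in\QQ(D_i)$, such that every primitive solution to
$Ax^r+By^s=Cz^t$ with $xyz\ne0$ has $Ax^r/Cz^t\in\bigcup_i\phi_i(D_i(\QQ))$.
\end{corollary}

We use none of Faltings' finiteness theorems, so Theorem~\ref{thrm:main} also
completes Chabauty's argument to a proof of the Mordell conjecture over $\QQ$.

The theorem follows from a rank bound in towers. A \emph{$p$-tower} is a
sequence $X=X_0\leftarrow X_1\leftarrow\cdots$ in which $X_n$ is a
$p^n$-covering of $X$ that is \emph{locally soluble}, meaning that it has points
over every completion of $K$. We write $\rk_p(Y/L)$ for the corank of the
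$p^\infty$-Selmer group of $\Jac(Y)$ over $L$. It is an upper bound for the
Mordell--Weil rank, and upper bounds for it can be certified by a finite descent.

\begin{theorem}\label{thrm:tower}
Let $X$ be a curve of genus $g\ge2$ over a number field $K$ of degree $d$. Let
$p>2^{4g^2}$ be a prime that is unramified in $K$ and above which $X$ has good
reduction. Then every $p$-tower over $X$ satisfies
$$\limsup_{n\to\infty}\frac{\rk_p(X_n/K)}{g(X_n)}\le d.$$
The inequality is strict if some endomorphism of $\Jac(X)$ over $\bar K$ is not
fixed by the Rosati involution, for instance if $X$ has an automorphism of order
at least $3$ over $\bar K$.
\end{theorem}

\begin{corollary}\label{cor:small}
Let $X$ be a curve of genus at least $2$ over $\QQ$ that satisfies this last
condition, let $p$ be as above and let $c\ge0$. There is an $n$ such that the
Jacobian of every locally soluble $p^n$-covering of $X$ has a quotient $A$ with
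$\rk A(\QQ)\le\dim A-c$.
\end{corollary}

We do not obtain a bound for $n$. We do not know if the condition on
endomorphisms can be dropped from Corollary~\ref{cor:small}, or if one can reach
$\rk<g$ when $d>1$.

The weak inequality in Theorem~\ref{thrm:tower} rests on the weak Leopoldt
theorem, in the Iwasawa-theoretic spirit of \cite{CK} and \cite{zehavi}. Since
$X_n\to X$ is not Galois over $K$, we also need a bound for coinvariants under
non-normal subgroups, which we prove by adapting an idea of Marshall
(\cite{marshall}). The strict inequality is modelled on the absence of universal
norms for supersingular elliptic curves (see \cite{CG}). Its main ingredient is
Lemma~\ref{lemma:norm}, a uniform version of that phenomenon for towers of
curves.

\section{Towers of covering curves}\label{sec:towers}

Until Section~\ref{sec:main} we fix $X$, $p$ and a $p$-tower as in
Theorem~\ref{thrm:tower}. We write $J=\Jac(X)$, $\Gamma=T_pJ$ and
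$\Gamma_n=p^n\Gamma$. The cover $X_n$ has geometric deck group
$\Gamma/\Gamma_n$ and genus $g_n=1+(g-1)p^{2gn}$.

Let $S$ consist of the infinite places, the places above $p$ and the places of
bad reduction, and let $\cX$ be the smooth projective model of $X$ over the ring
of $S$-integers. For a finite place $v$, the sets $X_n(K_v)$ are compact and
nonempty, so they contain a compatible system of points. Such a system identifies
$X_n$ over $K_v$ with the pull-back of $[p^n]:J\to J$ along an Abel--Jacobi
embedding, compatibly in $n$. In particular, $X_n$ extends to a finite \'etale
cover of $\cX$.

Put $K_\infty=K(J[p^\infty])$ and $G=\Gal(K_\infty/K)\subset\GL(\Gamma)$. The
fibre of the tower over a geometric point is a torsor under $\Gamma$. The group
$\pi_1(\cX)$ acts on it by affine maps and the geometric fundamental group gives
all translations. Hence the image is
$$\cG=\Gamma\rtimes G.$$
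An open subgroup $U\subset\cG$ gives a finite \'etale cover $\cX_U$ of $\cX$,
with generic fibre $X_U$. If $U=\Gamma_n\Gal(K_\infty/L)$, then
$X_U=X_n\times_KL$ and $[\cG:U]=p^{2gn}[L:K]$.

Let $G_m$ be the kernel of $G\to\GL(\Gamma/\Gamma_m)$. The groups
$\cG_m=\Gamma_mG_m$ are the congruence subgroups of
$\cG\subset\GL_{2g+1}(\ZZ_p)$. The group $\cG_1$ is pro-$p$ and torsion-free, so
$\Lambda=\ZZ_p[[\cG_1]]$ and $\bar\Lambda=\FF_p[[\cG_1]]$ are noetherian local
domains (see \cite{AB}). Ranks over these rings are taken over their skew fields
of fractions. A subscript $U$ on a module denotes coinvariants. The symbol
$o(\cdot)$ refers to $n\to\infty$, and in statements about subgroups
$U\subset\Gamma_nG$ it is uniform in $U$.

We define
$$\bH(U)=H^2(\cX_U,\ZZ_p(1)),\qquad
\bH_p(U)=\bigoplus_{v\mid p}H^2(X_U\times_KK_v,\ZZ_p(1)).$$
Let $\bP(U)\subset\bH_p(U)$ be the $\ZZ_p$-span of the Chern classes of line
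bundles and let $\bS(U)$ be its preimage in $\bH(U)$. By the Kummer sequence,
$\bH_p(U)/\bP(U)$ is the Tate module of a Brauer group. Hence $\bH(U)/\bS(U)$ is
a free $\ZZ_p$-module.

Suppose that $X_U=X_n\times_KL$. Let $G_{L,S}$ be the Galois group of the maximal
extension of $L$ unramified outside $S$. It has $p$-cohomological dimension at
most $2$ and there is a spectral sequence
\begin{equation}\label{eq:HS}
H^i\bigl(G_{L,S},H^j(X_{n,\bar K},\QQ_p(1))\bigr)\Rightarrow
H^{i+j}(\cX_U,\QQ_p(1)),
\end{equation}
with analogues for torsion coefficients and for local fields. The coefficients
for $j=0,1,2$ are $\QQ_p(1)$, $V_n:=V_p\Jac(X_n)$ and $\QQ_p$.

\begin{lemma}\label{lemma:selmer}
If $X_U=X_n\times_KL$, then $\rk_p(X_n/L)\le\rk\bS(U)$.
\end{lemma}
\begin{proof}
The left-hand side is the dimension of the space $H^1_f(L,V_n)$ of classes in
$H^1(G_{L,S},V_n)$ that lie in the span of the Kummer images at the places above
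$p$. The classes of degree $0$ in $\bH(U)\otimes\QQ$ form an extension of
$H^1(G_{L,S},V_n)$ by $H^2(G_{L,S},\QQ_p(1))$. Restriction to a closed point of
$X_U$, followed by the normalised trace, splits this extension and its local
analogues compatibly. The local splitting sends the Kummer class of a divisor of
degree $0$ to its Chern class, because line bundles on a point are trivial. So
$H^1_f(L,V_n)$ embeds in $\bS(U)\otimes\QQ$.
\end{proof}

Let $\bH$ and $\bH_p$ be the inverse limits of $\bH(U)$ and $\bH_p(U)$ under the
trace maps. They are $\cG$-modules and we write $z_U$ for the component at $U$ of
an element $z$. Our schemes have finite $p$-cohomological dimension and finite
cohomology with finite $p$-primary coefficients. By the usual construction (see
\cite[\S1.6]{FK}), there is a bounded complex $C$ of finitely generated free
$\Lambda$-modules such that $C_U$ represents $R\Gamma(\cX_U,\ZZ_p(1))$ for all
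open $U\subset\cG_1$, compatibly with traces and pull-backs. We have
$H^2(C)=\bH$. There is a similar complex for $\bH_p$.

\section{Coinvariants of torsion modules}

A theorem of Harris (see \cite[Theorem~2.1]{BLLS}) states that a finitely
generated torsion $\bar\Lambda$-module $Y$ satisfies
\begin{equation}\label{eq:harris}
\dim Y_{\cG_m}=O(p^{-m}[\cG:\cG_m]).
\end{equation}
We need a version for subgroups that do not shrink in the direction of $G$. As in
\cite{marshall}, we compare the coinvariants of several conjugate subgroups.

\begin{lemma}\label{lemma:coinv}
Let $Y$ be a finitely generated torsion $\bar\Lambda$-module. For open subgroups
$U\subset\Gamma_nG_1$ we have $\dim Y_U=o([\cG:U])$.
\end{lemma}
\begin{proof}
Put $h(U)=\dim Y_U/[\cG:U]$. This is invariant under conjugation in $\cG_1$ and,
since $\cG_1$ is pro-$p$, we have $h(U')\le h(U)$ for $U'\subset U$. For $H$ open
in $G_1$ put $h_\infty(H)=\lim_nh(\Gamma_nH)$. We must show that
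$h_\infty(G_1)=0$.

We claim that if $G_{m+1}\subsetneq H\subset G_m$, then $H$ has a subgroup
$H'\supset G_{m+1}$ of index $p$ with $h_\infty(H')\ge\frac12h_\infty(H)$. Since
$[G_m:G_{m+1}]\le p^{4g^2}$, the claim and (\ref{eq:harris}) give
$$h_\infty(G_1)\le2^{4g^2m}h(\cG_m)=O\bigl((2^{4g^2}/p)^m\bigr),$$
which proves the lemma.

Choose $\gamma\in\Gamma$ and $\lambda\in\Hom(\Gamma,\ZZ_p)$ such that the
homomorphism
$$\phi:H\to\FF_p,\qquad \sigma\mapsto p^{-m}\lambda(\sigma\gamma-\gamma)$$
is nonzero, and let $H'$ be its kernel. For $n>m$ let $\Gamma'$ be the kernel of
$p^{-n}\lambda:\Gamma_n\to\FF_p$. The coordinates $u=p^{-n}\lambda$ and $\phi$
identify $E=\Gamma_nH/\Gamma'H'$ with $\FF_p^2$. Conjugation by the translation
$ip^{n-m}\gamma$ acts on $E$ as $(u,\phi)\mapsto(u-i\phi,\phi)$. So the $p$ lines
$\ell_i:u+i\phi=0$ have conjugate preimages in $\cG_1$. The preimage of $\ell_0$
is $\Gamma'H$.

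Let $M$ be the $\FF_p[E]$-module dual to $Y_{\Gamma'H'}$. Put
$I=[\cG:\Gamma_nH]$ and $D=\dim M^E$. Since
$\Gamma_{n+1}\subset\Gamma'\subset\Gamma_n$, we have
$$D=h_\infty(H)I+o(I),\quad \dim M^{\ell_i}=pD+o(I),\quad
\dim M=p^2h_\infty(H')I+o(I).$$
A generator of $E/\ell_i$ acts on $M^{\ell_i}$ with $D$ Jordan blocks, so all but
$o(I)$ of them have size $p$. Let $N\subset M^E$ be the intersection of the
images of the $p$ norm maps $M^{\ell_i}\to M^E$. Then $\dim N=D+o(I)$.

Choose a linear projection $\rho:M\to M^E$ and send $x\in M$ to the function
$e\mapsto\rho(ex)$. This map is $E$-equivariant and injective on $M^E$, so it
embeds $M$ in the space of functions $E\to M^E$. We regard these functions as
polynomials in $u,\phi$ of degree less than $p$ in each variable. If
$x\in M^{\ell_i}$ has norm $-w$, then $x$ is a polynomial in $u+i\phi$ in which
$(u+i\phi)^{p-1}$ has coefficient $w$. Taking differences, we find for each
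nonzero $w\in N$ and each $j<p$ an element of $M$ with leading form
$w(u+i\phi)^j$. As $i$ varies, the forms $(u+i\phi)^j$ span a space of dimension
$j+1$. Therefore $\dim M\ge\frac12p(p+1)\dim N$, and the claim follows.
\end{proof}

\begin{lemma}\label{lemma:ranks}
\begin{enumerate}
\item Let $B$ be a map of rank $\rho$ between finitely generated free
$\Lambda$-modules. For $U\subset\Gamma_nG_1$, the map $B_U$ has rank at least
$(\rho-o(1))[\cG_1:U]$.
\item Let $f\in\FF_p[[\cG]]$ be nonzero. There is an $\eta>0$ such that, for
$U\subset\Gamma_nG$, right multiplication by $f$ on $\FF_p[U\backslash\cG]$ has
rank at least $(\eta-o(1))[\cG:U]$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1) we pass to a square submatrix of size and rank $\rho$. Its cokernel is a
quotient of a finite sum of modules $\Lambda/\Lambda f$ with $f\ne0$. Dividing
$f$ by a power of $p$ does not change the rank of $(\Lambda/\Lambda f)_U$, so we
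may assume that $f\not\equiv0\pmod p$ and apply Lemma~\ref{lemma:coinv} to
$\bar\Lambda/\bar\Lambda f$.

For (2), note that a finite normal subgroup of $\cG$ centralises $\Gamma$ and is
therefore trivial. By \cite[Theorem~A]{AB}, this implies that the noetherian ring
$R=\FF_p[[\cG]]$ is prime. By Goldie's theorem, the ideal $RfR$ contains a regular
element $f'=\sum_{i=1}^ta_ifb_i$. The module $R/Rf'$ is torsion over
$\bar\Lambda$. Lemma~\ref{lemma:coinv}, applied to $U\cap\cG_1$, shows that $f'$
acts on $\FF_p[U\backslash\cG]$ with rank $(1-o(1))[\cG:U]$. We take $\eta=1/t$.
\end{proof}

\section{Norms of divisor classes over local fields}

In this section we fix a place $v\mid p$ and an integer $a\ge0$. Let $W$ be the
ring of integers of $K_v$, which is unramified over $\ZZ_p$, and let $\cJ$ be the
abelian scheme over $W$ that extends $J$. Let $k=K_v(J[p])$ and choose compatible
primitive roots of unity $\zeta_m$ of order $p^m$. For large $n$ we put $m=n-a$
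and
$$Y_n=X_n\times_Kk(\zeta_m).$$
By Section~\ref{sec:towers}, there are unramified maps $Q_n:Y_n\to J$ such that
$Q_n$ pulls back to $[p]\circ Q_{n+1}$ on $Y_{n+1}$. All valuations are
normalised by $\ord(p)=1$.

We will construct regular models of $Y_n$ on which the differentials that come
from $\cJ$ and $\zeta_m$ generate all differentials, up to a factor $p^3$. The
recursion for differents that we use is of the kind introduced by Tate and
Faltings (see \cite{faltings}).

A \emph{model} of $Y_n$ is a regular scheme $\cY$, projective and flat over $W$,
with generic fibre $Y_n$, such that $Q_n$ extends to $\cY\to\cJ$ and the reduced
special fibre $D$ has strict normal crossings. We put
$\Omega_\cY=\Omega^1_{\cY/W}(\log D)$, where $W$ carries the trivial logarithmic
structure. Let $\cM_\cY\subset\Omega_\cY$ be generated by $\dlog\zeta_m$ and the
forms $Q_n^*\omega$ with $\omega\in H^0(\cJ,\Omega^1_{\cJ/W})$. Let $\cI_\cY$ be
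the zeroth Fitting ideal of $\Omega_\cY/\cM_\cY$. It is the unit ideal on the
generic fibre, because $Q_n$ is unramified.

Let $A$ be the completed local ring of $\cY$ at a closed point. We choose
parameters $x,y$ such that $D$ is given by $x$ or by $xy$. Then
$A=W'[[x,y]]/(h)$ with $W'/W$ unramified, and any element of the kernel whose
constant term has valuation $1$ can serve as $h$. In particular we can take
$h=\Phi(z)$, where $\Phi$ is the cyclotomic polynomial of order $p^m$ and $z$
lifts $\zeta_m$. With the basis $\dlog x,dy$ or $\dlog x,\dlog y$ we get
\begin{equation}\label{eq:pres}
\Omega_\cY\otimes A=A^2/A\,dh,\qquad dh=\Phi'(\zeta_m)\,dz\in p^{m-1}A\,dz.
\end{equation}
Hence $\Omega_\cY/p^{m-1}$ is locally free of rank $2$ over $\cO_\cY/p^{m-1}$.

\begin{lemma}\label{lemma:scale}
Let $i\in\{0,1\}$ and let $\pi:\cY'\to\cY$ be a morphism of models that extends
$Y_{n+i}\to Y_n$. Let $R=K_{\cY'}-\pi^*K_\cY$ be its ramification divisor. Then
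$$p^{2i}\cI_{\cY'}=\cI_\cY\cdot\cO_{\cY'}(-R-D'+\pi^*D).$$
\end{lemma}
\begin{proof}
Consider a map $A\to A'$ of completed local rings. It sends each parameter that
defines a component of $D$ to a unit times a monomial in the parameters that
define $D'$. We lift it to a map of power series rings with the same property.
The image $h'$ of $h$ is a defining equation for $A'$. So the Jacobian matrix of
the lift presents $\Omega^1_{\cY'/\cY}\otimes A'$ and its determinant defines $R$.
The determinant of the logarithmic Jacobian matrix $T$ then defines
$R+D'-\pi^*D$.

Let $M\subset A^2$ and $M'\subset A'^2$ be the preimages of $\cM_\cY$ and
$\cM_{\cY'}$. Their $2\times2$ minors generate $\cI_\cY$ and $\cI_{\cY'}$. The
image of $\cM_\cY$ in $\Omega_{\cY'}$ generates $p^i\cM_{\cY'}$, since
$[p]^*\omega=p\omega$ and $\zeta_m=\zeta_{m+1}^p$. The relation $dh'$ lies in
$T(M)$ and, by (\ref{eq:pres}), in $p^iM'$. Hence $A'\,T(M)=p^iM'$. Now take
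minors.
\end{proof}

Let $E$ be a complete discretely valued field of characteristic $0$ that contains
$\zeta_2$, with uniformiser $\varpi$ and ramification index $e$. Note that
$p\mid e$. Suppose that its residue field $\kappa$ has characteristic $p$ and is
finite or a function field in one variable over a finite field. We write
$\bar\Omega_E=\Omega^1_{\cO_E}(\log)/p$. We have
$\cO_E/p\cong\kappa[\varpi]/(\varpi^e)$, and $\bar\Omega_E$ is free over this
ring on $\dlog\varpi$ and, if $\kappa$ is infinite, the differential of a
separating element of $\kappa$.

\begin{lemma}\label{lemma:different}
\begin{enumerate}
\item If $u\in E^*$ and $\dlog u=0$ in $\bar\Omega_E$, then
$u\in E^{*p}(1+p\cO_E)$.
\item If $\dlog u_1,\ldots,\dlog u_\nu$ span a submodule of $\bar\Omega_E$ that
can be generated by $r$ elements, then the different of
$E(u_1^{1/p},\ldots,u_\nu^{1/p})/E$ has valuation at most $r+\nu/p$.
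\end{enumerate}
\end{lemma}
\begin{proof}
For (1), write $u=\varpi^ju_0$ with $u_0$ a unit. The coefficient of
$\dlog\varpi$, taken modulo $\varpi$, shows that $p\mid j$. Then $du_0=0$, so
$u_0$ lies in $\kappa^p[\varpi^p]$ modulo $p$ and is a $p$th power modulo $p$.

For (2), consider first a single $u$. Up to replacing $u$ by another generator of
the same Kummer extension, it is a unit or a uniformiser. The derivative of
$t^p-u$ then bounds the valuation of the different by $1+1/p$. If $\dlog u=0$, we
can assume that $u\in1+p\cO_E$. Choose $b\in E$ with $\ord(b)=1/p$. The
polynomial $((1+bt)^p-u)/b^p$ is monic and integral, and its derivative at a root
has valuation $1/p$. So in this case the bound is $1/p$.

By Nakayama's lemma, at most $r$ of the $\dlog u_i$ generate the span. We adjoin
the corresponding roots first. After that, all the $\dlog u_i$ vanish modulo $p$,
and the bound follows from transitivity of the different.
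\end{proof}

\begin{lemma}\label{lemma:model}
For all large $n$, the curve $Y_n$ has a model $\cY$ with
$p^3\Omega_\cY\subset\cM_\cY$.
\end{lemma}
\begin{proof}
We first describe $Y_{n+1}\to Y_n$ near a point of a model $\cY$ of $Y_n$. Each
character $J[p]\to\mu_p$ extends to $\cJ[p]\to\mu_p$ over $\cO_k$, so
multiplication by $p$ gives a $\mu_p$-torsor over $\cJ_{\cO_k}$. Locally this
torsor is obtained by extracting the $p$th root of a unit $f$. The forms
$\dlog f$ glue to a global section of $\Omega^1_{\cJ_{\cO_k}/W}/p$. Such a section
is the sum of an invariant differential and an element of $\Omega^1_{\cO_k/W}/p$.
The module $\Omega^1_{\cO_k/W}$ is killed by a fixed power of $p$, so by
(\ref{eq:pres}) it maps into $p\Omega_\cY$ when $n$ is large. We conclude that
$Y_{n+1}$ is locally obtained by adjoining $p$th roots of $\nu=2g+1$ units, one of
them $\zeta_m$, whose logarithmic differentials lie in $\cM_\cY+p\Omega_\cY$.

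Fix one such large $n$. By resolution of singularities for arithmetic surfaces
and Lemma~\ref{lemma:scale} with $i=0$, there is a model $\cY$ for which
$\cI_\cY=\cO(-Z)$ is invertible. The divisor $Z$ is vertical, so
$Z\le b\dv(p)$ for some real number $b$. We will construct a model of $Y_{n+1}$
with the same properties, in which $b$ is replaced by
$$b'=\max(b-\tfrac12,\tfrac52).$$
By iteration we get $p^3\in\cI_\cY$ for all large $n$. This suffices, because a
module is killed by its Fitting ideal.

Let $E$ be the completed function field of $\cY$ at a component of $D$ and let
$t\le b$ be the valuation of $\cI_\cY$ there. If $t\ge2$, then one of the two
elementary divisors of $(\Omega_\cY/\cM_\cY)\otimes\cO_E$ is divisible by $p$, so
the image of $\cM_\cY$ in $\bar\Omega_E$ is cyclic. In any case, every submodule
of $\bar\Omega_E$ is generated by two elements. Let $\mathfrak d$ be the different
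over $E$ of a completion of the function field of $Y_{n+1}$. Since $\nu/p\le1/2$,
Lemma~\ref{lemma:different} gives $\ord\mathfrak d\le3/2$ if $t\ge2$ and
$\ord\mathfrak d\le5/2$ otherwise. In both cases
\begin{equation}\label{eq:step}
t+\ord\mathfrak d-2\le b'.
\end{equation}

Let $\pi:\cY'\to\cY$ be the minimal resolution of the normalisation of $\cY$ in
$Y_{n+1}$, with ramification divisor $R$. Consider the real divisor
$$\Delta=\pi^*Z+R-(2+b')\dv(p).$$
By (\ref{eq:step}), its positive part $\Delta_+$ is supported on the exceptional
curves of the resolution. For an exceptional curve $\Theta$ we have
$\Delta\cdot\Theta=K_{\cY'}\cdot\Theta\ge0$, by minimality. Hence
$\Delta_+^2\ge\Delta\cdot\Delta_+\ge0$. The intersection form on the exceptional
curves is negative definite, so $\Delta_+=0$. The reduced special fibre $D'$
satisfies $D'\le\pi^*D$, and therefore
\begin{equation}\label{eq:newZ}
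\pi^*Z+R+D'-\pi^*D-2\dv(p)\le b'\dv(p).
\end{equation}
We make $\cY'$ into a model by repeatedly blowing up singular points of $D'$. At a
point of multiplicity $\mu\ge2$, this replaces $K_{\cY'}+D'$ by its pull-back plus
$2-\mu$ times the new curve. So (\ref{eq:newZ}) is preserved. By
Lemma~\ref{lemma:scale}, the left-hand side of (\ref{eq:newZ}) on the resulting
model is the divisor of $\cI_{\cY'}$.
\end{proof}

\begin{lemma}\label{lemma:norm}
For all large $n$, the norm map $\Pic(Y_{n+4})\to\Pic(Y_n)$ has its image in
$p\Pic(Y_n)$.
\end{lemma}
\begin{proof}
By Lichtenbaum's duality theorem (\cite{licht}), evaluation at closed points gives
a perfect pairing between $\Pic(Y_n)/p$ and $\Br(Y_n)[p]$. It is therefore enough
to show that each $\alpha\in\Br(Y_n)[p]$ vanishes at each closed point of
$Y_{n+4}$. Let $F$ be the residue field of such a point. With $\cY$ as in
Lemma~\ref{lemma:model}, the point gives a map $\Spec\cO_F\to\cY$. Let $A$ be the
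local ring of $\cY$ at the image of the closed point and let $B=A[1/p]$.

The module $\Omega=\Omega^1_{\cO_F/W}(\log)$ is cyclic and, as $\zeta_m\in F$, its
annihilator is divisible by $p^4$. The image of $\cM_\cY$ lies in $p^4\Omega$,
because $\zeta_m$ is a $p^4$th power in $F$ and the value of $Q_n$ lies in
$p^4\cJ(\cO_F)$. Since $p^3\Omega_\cY\subset\cM_\cY$, the image of $\Omega_\cY$
lies in $p\Omega$. Lemma~\ref{lemma:different} now shows that $B^*$ maps into
$F^{*p}(1+p\cO_F)$. The Hilbert symbol of order $p$ vanishes on a pair $u,w$ of
principal units if $\ord(u-1)+\ord(w-1)>p/(p-1)$. As $p$ is odd, every symbol
algebra $(u,w)$ of degree $p$ with $u,w\in B^*$ splits over $F$.

It remains to see that $\alpha$ is a sum of such symbols in $\Br(B)$. The ring $B$
is a Dedekind domain, equal to $A[1/x]$ or $A[1/xy]$ for parameters $x,y$. For
$i=1,2$ we have the localisation sequences
$$K_i(A)\to K_i(A[1/x])\to K_{i-1}(A/x),$$
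$$K_i(A[1/x])\to K_i(A[1/xy])\to K_{i-1}((A/y)[1/x]).$$
Here $A/x$ is a discrete valuation ring and $(A/y)[1/x]$ is a field. In both
sequences, the last group is generated by images of units if $i=1$ and of symbols
of units if $i=2$. Since $A$ is local, $K_1(A)=A^*$ and $K_2(A)$ is generated by
symbols (\cite{DS}). It follows that $K_1(B)=B^*$ and that $K_2(B)$ is generated
by symbols of units.

Let $\mathcal K$ be the fraction field of $B$. Because $K_1(B)=B^*$, the sequence
$$K_2(B)\to K_2(\mathcal K)\to\bigoplus_{\mathfrak q}(B/\mathfrak q)^*\to0$$
is exact, where $\mathfrak q$ runs through the maximal ideals. By the
Merkurjev--Suslin theorem (\cite{MS}) we have
$K_2(\mathcal K)/p\cong\Br(\mathcal K)[p]$. A representative of $\alpha$ has tame
symbols that are $p$th powers, since $\alpha$ is unramified on $B$. We can
therefore change it by an element of $pK_2(\mathcal K)$ so that it comes from
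$K_2(B)$. As $\Br(B)$ injects into $\Br(\mathcal K)$, this completes the proof.
\end{proof}

The point from which the lemma holds depends on $a$, but the number of steps does
not. This independence is essential in Section~\ref{sec:tower}.

\section{Ranks of the covering curves}

\begin{lemma}\label{lemma:leopoldt}
If $X_U=X_n\times_KL$, then $\rk\bH(U)\le[L:\QQ]\,g_n+o([\cG:U])$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{eq:H3}
\varinjlim_UH^3(\cX_U,\mu_{p^\infty})=0.
\end{equation}
Let $\Pi$ be the geometric pro-$p$ fundamental group of $X$ and let $M$ be the
abelianisation of $[\Pi,\Pi]$. The groups $H^2(X_{n,\bar K},\mu_{p^\infty})$ have
direct limit $0$, and $\mu_{p^\infty}\subset K_\infty$. By the analogue of
(\ref{eq:HS}), the left-hand side of (\ref{eq:H3}) is
$H^2(G_{K_\infty,S},\Hom(M,\QQ_p/\ZZ_p))$.

Let $R=\ZZ_p[[\Gamma]]$, with augmentation ideal $I$. The standard cell
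decomposition of a surface gives $M$ as the middle homology of a complex
$R\to R^{2g}\to R$. The first map has entries $\pm(\gamma_i-1)$, for a basis
$\gamma_i$ of $\Gamma$. These have no common factor, so $M$ is torsion-free over
$R$ and embeds in a free module. Let $M_j$ be the $\ZZ_p$-saturation of $I^jM$ in
$M$. Since $I^j$ is saturated in $R$, we have $\bigcap M_j=0$, so
$M=\varprojlim M/M_j$. The group $G_{K_\infty,S}$ acts $R$-linearly on $M$ and
trivially on $M/IM$, which is a quotient of $\bigwedge^2\Gamma$. Hence it acts
trivially on each of the free $\ZZ_p$-modules $M_j/M_{j+1}$.

Thus $\Hom(M,\QQ_p/\ZZ_p)$ is a union of successive extensions of the trivial
module $\QQ_p/\ZZ_p$. The weak Leopoldt theorem (\cite[Theorem~10.3.25]{NSW})
states that $H^2(G_{L',S},\QQ_p/\ZZ_p)=0$ if $L'$ is the cyclotomic
$\ZZ_p$-extension of a number field. The field $K_\infty$ is a union of such
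fields, and (\ref{eq:H3}) follows.

The Pontryagin dual of the group in (\ref{eq:H3}) is the third homology of
$\Hom_\Lambda(C,\Lambda)$, which has the same rank as $H^3(C)$. So $H^3(C)$ is
torsion. We apply Lemma~\ref{lemma:ranks}(1) to the two differentials next to
$C^3$ and to the group $U\cap\cG_1$. Since pull-back is injective on rational
cohomology, we obtain
$$\dim H^3(\cX_U,\QQ_p(1))=o([\cG:U]).$$
By (\ref{eq:HS}), the same bound holds for $H^2(G_{L,S},V_n)$. We have
$H^0(G_{L,S},V_n)=0$, and each complex conjugation has trace $0$ on $V_n$. Tate's
Euler characteristic formula therefore gives
$$\dim H^1(G_{L,S},V_n)=[L:\QQ]\,g_n+o([\cG:U]).$$
The other two terms of degree $2$ in (\ref{eq:HS}) have total dimension at most
$1+[L:K]\,\#S$, which is $o([\cG:U])$.
\end{proof}

The cup product and the local invariant maps give a $\ZZ_p$-valued pairing
$(\ ,\ )_U$ on $\bH_p(U)$. It is perfect after tensoring with $\QQ$ and it makes
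trace and pull-back adjoint. We apply it to elements of $\bH(U)$ through their
localisations.

\begin{lemma}\label{lemma:pairing}
There are $z\in\bH$, $y\in\bH_p$ and a nonzero measure $f\in\ZZ_p[[\cG]]$ such
that
$$((\sigma z)_U,(\tau y)_U)_U=f(\tau^{-1}U\sigma)$$
for all open subgroups $U$ and all $\sigma,\tau\in\cG$.
\end{lemma}
\begin{proof}
For any $z$ and $y$, put $f(\sigma N)=((\sigma z)_N,y_N)_N$ for open normal
subgroups $N$. If $N\subset U$, then adjointness gives
$$((\sigma z)_U,(\tau y)_U)_U=\sum_{u\in U/N}((\tau^{-1}u\sigma z)_N,y_N)_N.$$
So $f$ is a measure and the formula holds. It remains to find $z,y,U$ with
$(z_U,y_U)_U\ne0$.

We take $U=\cG_n$, so that $L=K(J[p^n])$. By Poitou--Tate duality, the image of
$H^1(G_{L,S},V_n)$ in the sum of the groups $H^1(L_w,V_n)$, for $w$ above $S$, is
its own annihilator. These groups vanish for $w\nmid p$ and their sum has dimension
$2[L:\QQ]\,g_n$. By (\ref{eq:HS}), the map $\bH(U)\to\bH_p(U)$ has rank at least
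$[L:\QQ]\,g_n\ge[\cG:U]$. So the pairing between $\bH(U)$ and $\bH_p(U)$ has rank
at least $[\cG:U]$.

Let $\rho$ be the rank of the module of cocycles in $C^2$ and choose an injection
of $\Lambda^\rho$ into this module. By Lemma~\ref{lemma:ranks}(1), its image in
$C^2_U$ has rank at least $(\rho-o(1))[\cG_1:U]$, while the cocycles in $C^2_U$
have rank at most $(\rho+o(1))[\cG_1:U]$. Hence the cokernel of $\bH\to\bH(U)$ has
rank $o([\cG:U])$. The same argument applies to $\bH_p\to\bH_p(U)$. For large $n$,
the pairing therefore cannot vanish on the two images.
\end{proof}

Since $p$ is unramified in $K$, the field $K(\mu_{p^m})$ has a unique subfield
$L_m$ of degree $p^{m-1}$ over $K$. It is contained in $K(J[p^m])$.

\begin{lemma}\label{lemma:saving}
There is a $\delta>0$ such that, for every fixed $a\ge0$,
$$\limsup_{n\to\infty}\frac{\rk_p(X_n/L_{n-a})}{[L_{n-a}:K]\,g_n}\le d-\delta.$$
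\end{lemma}
\begin{proof}
Take $z,y,f$ from Lemma~\ref{lemma:pairing} and write $f=p^{e-1}f_0$ with
$f_0\not\equiv0\pmod p$. Let $\eta$ be the constant that
Lemma~\ref{lemma:ranks}(2) gives for $f_0$ modulo $p$, and put
$$j=e+\max_{v\mid p}\,\ord_p[K_v(J[p]):K_v].$$
None of these depend on $a$. Let $U_n=\Gamma_n\Gal(K_\infty/L_{n-a})$. For large
$n$ we write $U=U_n$ and $U'=U_{n+4j}$, so that $[U:U']=p^{4j(2g+1)}$. Let $N$
denote the trace from level $U'$ to level $U$ and consider
$$\Psi:\bH(U')\to(\ZZ/p^e\ZZ)^{U\backslash\cG},\qquad
x\mapsto\bigl((Nx,(\tau y)_U)_U\bigr)_{U\tau}.$$

After base change from $K$ to $k=K_v(J[p])$, the map $X_{U'}\to X_U$ is a disjoint
union of copies of $Y_{n+4j}\to Y_n$. By Lemma~\ref{lemma:norm}, applied $j$ times,
the norm of a line bundle on $X_{U'}\times_KK_v$ becomes divisible by $p^j$ over
$k$. Taking the norm back to $K_v$, we see that $[k:K_v]$ times its class is
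divisible by $p^j$. Hence $N\bP(U')$ pairs into $p^e\ZZ_p$ with all of $\bH_p(U)$.
It follows that $\Psi$ factors through the free module $\bH(U')/\bS(U')$.

The values of $\Psi$ on the elements $(\sigma z)_{U'}$ form the matrix
$(f(\tau^{-1}U\sigma))$ modulo $p^e$. This is $p^{e-1}$ times the matrix of right
multiplication by $f_0$ on $\ZZ_p[U\backslash\cG]$. So the image of $\Psi$
contains an $\FF_p$-vector space of dimension at least $(\eta-o(1))[\cG:U]$, and
$$\rk\bS(U')\le\rk\bH(U')-(\eta-o(1))\,p^{-4j(2g+1)}[\cG:U'].$$
Lemmas~\ref{lemma:selmer} and \ref{lemma:leopoldt} give the result, with
$\delta=\eta\,p^{-4j(2g+1)}/(g-1)$.
\end{proof}

\section{Proof of Theorem~\ref{thrm:tower}}\label{sec:tower}

The weak inequality follows from Lemmas~\ref{lemma:selmer} and
\ref{lemma:leopoldt} with $L=K$. For the strict inequality we have to descend
Lemma~\ref{lemma:saving} from $L_{n-a}$ to $K$. We do this by showing that most of
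$V_n$ is induced from $L_{n-a}$.

By assumption there is a nonzero endomorphism $\phi$ of $J$ over $\bar K$ with
$\phi^\dagger=-\phi$. If $X$ has an automorphism $\theta$ of order at least $3$,
then $\phi=\theta-\theta^{-1}$ will do, since automorphisms of $X$ act faithfully
on $J$ and $\theta^\dagger=\theta^{-1}$. Let
$\langle\ ,\ \rangle:\Gamma\times\Gamma\to\ZZ_p$ be the Weil pairing. The group
$G$ multiplies it by the cyclotomic character $\chi$. The form
$\langle x,\phi x'\rangle$ is symmetric and nonzero. Let $\phi_1,\ldots,\phi_h$ be
the Galois conjugates of $\phi$. Then
$$q(x)=\prod_{i=1}^h\langle x,\phi_ix\rangle$$
is a nonzero form of degree $2h$ on $\Gamma$, and
$q(\sigma x)=\chi(\sigma)^hq(x)$ for $\sigma\in G$.

Let $n>a\ge1$ and put $L=K(J[p^n])$. The space
$M=H^1_f(L,V_n)\otimes\bar\QQ_p$ is a representation of
$(\Gamma/\Gamma_n)\rtimes\Gal(L/K)$. For an intermediate field $L'$, its
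$\Gal(L/L')$-invariants have dimension $\rk_p(X_n/L')$. Fix a faithful character
$\psi$ of $\ZZ/p^n\ZZ$. For $x\in\Gamma/\Gamma_n$, let $M_x$ be the eigenspace for
the character $\psi(\langle x,\cdot\rangle)$ of the deck group. An element
$\sigma\in\Gal(L/K)$ sends $M_x$ to $M_{\sigma*x}$, where
$$\sigma*x=\chi(\sigma)^{-1}\sigma x,\qquad q(\sigma*x)=\chi(\sigma)^{-h}q(x).$$
We call $x$ \emph{special} if $hq(x)\equiv0\pmod{p^a}$. The proportion
$\epsilon_a$ of special elements does not depend on $n$. It tends to $0$ as
$a\to\infty$, because the zeros of $q$ have Haar measure $0$.

Suppose that $x$ is not special and that $\sigma*x=x$. Then
$\ord_p(\chi(\sigma)^h-1)>n-a+\ord_p(h)$, so $\sigma$ fixes $L_{n-a}$. The sum of
the eigenspaces in the orbit of $x$ is therefore induced from the normal subgroup
$\Gal(L/L_{n-a})$. Its invariants under that subgroup have $[L_{n-a}:K]$ times the
dimension of its invariants under $\Gal(L/K)$. So the elements that are not
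special contribute at most $\rk_p(X_n/L_{n-a})/[L_{n-a}:K]$ to $\rk_p(X_n/K)$.

The set of special elements is stable under $\Gal(L/K)$ and under multiplication
by units. It therefore cuts out a $G_{K,S}$-stable direct summand $V'$ of $V_n$.
Each nontrivial character of the deck group occurs $2g-2$ times in $V_n$, so
$\dim V'\le2+2\epsilon_ag_n$. Let $K'=K(J[p])$. The automorphisms of the pro-$p$
group $\Pi$ that act trivially on its Frattini quotient $J[p]$ form a pro-$p$
group. Since $T_p\Jac(X_n)$ is the abelianisation of an open subgroup of $\Pi$, it
follows that $G_{K',S}$ acts on $V_n$ through a pro-$p$ group. The reduction of a
stable lattice in $V'$ is then a successive extension of trivial
$G_{K',S}$-modules. Hence
$$\dim H^1(G_{K,S},V')\le c_0\dim V',\quad\mbox{where }
c_0=\dim H^1(G_{K',S},\FF_p).$$

Adding the two contributions and using Lemma~\ref{lemma:saving}, we find
$$\limsup_{n\to\infty}\frac{\rk_p(X_n/K)}{g_n}\le d-\delta+2c_0\epsilon_a.$$
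The constants $\delta$ and $c_0$ do not depend on $a$. Letting $a$ tend to infinity
gives the bound $d-\delta$.\qed

\section{Proof of Theorem~\ref{thrm:main} and the corollaries}\label{sec:main}

By the theorem of Chevalley and Weil (see \cite[\S5]{stoll}), a curve has only
finitely many locally soluble $N$-coverings up to isomorphism, and they form a
covering collection. A $3$-covering has automorphisms of order $3$ over $\bar K$.
After replacing $X$ by each of its locally soluble $3$-coverings, we may therefore
assume that the strict inequality of Theorem~\ref{thrm:tower} holds for $X$ and
all large $p$.

The locally soluble $p^n$-coverings of $X$, for $n\ge0$, form a tree with finitely
many vertices at each level. An infinite path from the root is a $p$-tower. Call a
vertex $D$ \emph{good} if $\rk_p(D/K)\le d\,g(D)-c$. By Theorem~\ref{thrm:tower},
every infinite path contains a good vertex. By K\"onig's lemma, there is an $n$
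such that every vertex of level $n$ covers a good vertex. The good vertices of
level at most $n$ form the covering collection required in
Theorem~\ref{thrm:main}. Their Jacobians also provide the quotients required in
Corollary~\ref{cor:small}, where no preliminary $3$-covering is needed.

For Corollary~\ref{cor:fermat}, we start as in \cite[\S3]{DG} with a Galois cover
of $\PP^1$ over $\bar\QQ$ that is branched only over $0,1,\infty$, with
ramification indices $r,s,t$. The compositum of its Galois conjugates has the same
indices. It corresponds to a subgroup of the geometric fundamental group of
$\PP^1\setminus\{0,1,\infty\}$ that is normal in the arithmetic one. The section
given by a rational base point then yields a model $X\to\PP^1$ over $\QQ$, which
is a torsor under a finite group scheme away from the branch points. Its genus is
at least $2$, by the Riemann--Hurwitz formula.

By \cite[\S3]{DG}, the fibres over the values $Ax^r/Cz^t$ of the primitive
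solutions with $xyz\ne0$ are unramified outside a fixed finite set of primes. By
Hermite's theorem, these values lift to rational points on finitely many twists of
$X\to\PP^1$. We apply Theorem~\ref{thrm:main} with $K=\QQ$ and $c=1$ to each of
these twists.\qed

\end{document}
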